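\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\m}{M_{inv}(d,\Z)}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Orbit closures and stationary measures on tori]{Orbit closures
and stationary measures on tori without semisimplicity}
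\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Toral endomorphism, orbit closure, random walk, stationary
measure, entropy}

\begin{abstract}
Let $\Gamma$ be a sub-semigroup of $GL(d,\Z)$ whose Zariski closure is
generated by unipotent elements. We prove that every $\Gamma$-orbit
closure in $\T^d$ is a finite union of translates of subtori, and that
the random walks on $\Gamma$ with a first moment equidistribute in it in
Ces\`aro average. Neither irreducibility nor semisimplicity is assumed.
For semigroups of possibly non-invertible endomorphisms having no abelian
and no compact composition factor, we classify the stationary measures,
with no moment condition.
\end{abstract}
\maketitle

\section{Introduction and main results}\label{intro}

Furstenberg showed in \cite{F} that a non-lacunary semigroup of integers
leaves no infinite proper closed subset of the circle invariant. More
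generally, a sub-semigroup $\Gamma$ of $\m=GL(d,\R)\cap M(d,\Z)$ has the
\emph{ID-property} if its infinite invariant subsets in
$\T^d=\R^d/\Z^d$ are all dense. Berend \cite{B} determined the
commutative semigroups with this property, and Margulis \cite{Ma} asked
for which $\Gamma$ all orbit closures are finite unions of manifolds.
Guivarc'h and Urban \cite[Theorem 1.1]{GU} proved the ID-property for
$d>1$ when $\Gamma$ is strongly irreducible on $\R^d$ and contains a
proximal and expanding element. Muchnik \cite{Mu} characterized the
ID-property in general. This property forces irreducibility over $\Q$, so
it says nothing about reducible actions.

For automorphisms with \emph{semisimple} Zariski closure much more is
known. Orbit closures were studied by Guivarc'h and Starkov \cite{GS} and
by Muchnik \cite{Mu}. Stationary measures were classified, and
equidistribution was proved, by Bourgain, Furman, Lindenstrauss and Mozes
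\cite{BFLM}, Benoist and Quint \cite{BQ1,BQ3}, B\'enard and de Saxc\'e
\cite{BS}, and He and de Saxc\'e \cite{HS}, under moment conditions.
Recently Frisch and Vigdorovich \cite{FV} removed the moment condition
from the classification of stationary measures, in particular for groups
which are strongly irreducible on $\R^d$ or whose Zariski closure is
semisimple without compact factors.

Beyond the semisimple case, Eskin and Lindenstrauss \cite{EL} describe
stationary measures under a first moment and a uniform expansion
condition. They also treat invariant measures when the Zariski closure is
generated by unipotent elements. He, Lakrec and Lindenstrauss obtained
equidistribution and orbit closures for affine walks with strongly
irreducible linear part \cite{HLL1}, and for block triangular groups
whose growth on the invariant subtorus is small compared with a spectral
gap \cite{HLL2}.

In this paper we describe orbit closures without semisimplicity, and
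stationary measures without semisimplicity, invertibility or moments.

We first fix some terminology. All semigroups contain the identity. Let
$G$ be the Zariski closure of $\Gamma$ in $GL(d,\R)$, which is a group.
Let $G_0$ be its Zariski identity component and $\Gamma_0=\Gamma\cap
G_0$. A \emph{constituent} of $\Gamma$ is a composition factor of the
$\Gamma_0$-module $\R^d$. It is \emph{trivial}, \emph{abelian} or
\emph{compact} if $\Gamma_0$ acts on it trivially, by commuting maps, or
by isometries of a Euclidean norm, respectively. We consider two
hypotheses.
\begin{itemize}
\item[$(H_1)$] On every non-trivial constituent, $G_0$ acts through a
non-compact semisimple group.
\item[$(H_2)$] No constituent is abelian or compact.
\end{itemize}
They put no restriction on the way the constituents are glued together.
Condition $(H_1)$ holds whenever $G_0$ is generated by unipotent
elements.

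A \emph{coset} is a translate of a subtorus, and it is \emph{rational} if
it contains a torsion point. It carries a normalized Haar measure. A
probability measure $\mu$ \emph{generates} $\Gamma$ if its support
generates $\Gamma$ as a semigroup. It has a \emph{first moment} if
$\int\log\|g\|\,d\mu(g)<\infty$. We put
\[
P_N=\frac1N\sum_{n=0}^{N-1}\mu^{*n}.
\]

Our first main result is the following.

\begin{theorem}\label{main}
Let $\Gamma$ be a sub-semigroup of $GL(d,\Z)$ satisfying $(H_1)$.
\begin{itemize}
\item[(a)] For every $x\in\T^d$, the set $\overline{\Gamma x}$ is a
finite union of cosets.
\item[(b)] This set is the support of a $\Gamma$-invariant measure $m_x$,
which is a finite convex combination of Haar measures of cosets, such
that $P_N*\delta_x\to m_x$ for every $\mu$ which generates $\Gamma$ and
has a first moment.
\item[(c)] If no constituent is trivial, every closed $\Gamma$-invariant
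subset of $\T^d$ is a finite union of rational cosets.
\end{itemize}
\end{theorem}

For example, the theorem applies to every semigroup of integer matrices
which is Zariski dense in the group of block upper triangular matrices
with diagonal blocks in $SL(d_1),\dots,SL(d_r)$, for arbitrary
$d_i\ge1$. Among the sub-semigroups of $GL(d,\Z)$ for which $G$ is
connected and its solvable radical is unipotent, $(H_1)$ is necessary as
well as sufficient for (a); see Remark \ref{rcompact}.

For non-invertible endomorphisms, (a) can fail even under $(H_2)$ (Remark
\ref{rliouville}). The stationary measures, that is, the probability
measures $\nu$ with $\mu*\nu=\nu$, are nevertheless rigid. This is our
second main result.

\begin{theorem}\label{measures}
Let $\Gamma$ be a sub-semigroup of $\m$ satisfying $(H_2)$, and let $\mu$
be any probability measure generating $\Gamma$. Then every ergodic
$\mu$-stationary measure on $\T^d$ is a finite convex combination of Haar
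measures of rational cosets of $\Gamma_0$-invariant subtori. If
$\Gamma\subset GL(d,\Z)$, it is $\Gamma$-invariant.
\end{theorem}

The next statement contains the main theorem of \cite{GU} and adds its
measure-theoretic counterpart.

\begin{corollary}\label{cor}
Let $\Gamma\subset\m$ be strongly irreducible on $\R^d$, with $G_0$
non-abelian. Then $\Gamma$ has the ID-property and, for every $\mu$
generating $\Gamma$, Haar measure is the only non-atomic
$\mu$-stationary measure on $\T^d$.
\end{corollary}

The main tool for Theorem \ref{main} allows arbitrary abelian
constituents. For connected $G$ we consider the following condition.
\begin{itemize}
\item[$(H_3)$] $\Gamma\subset GL(d,\Z)$, the measure $\mu$ generates
$\Gamma$ and has a first moment, and its top Lyapunov exponent is
positive on every non-abelian constituent.
\end{itemize}

\begin{theorem}\label{tool}
Assume that $G$ is connected and that $(H_3)$ holds. Let $\nu$ be an
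ergodic $\mu$-stationary measure on $\T^d$. Then there is a
$\Gamma$-invariant subtorus $T$ such that $\nu$ is invariant under
translations by $T$, and the image of $\nu$ in $\T^d/T$ is carried by
finitely many rational cosets of an invariant subtorus on which $\Gamma$
acts through a solvable group.
\end{theorem}

For automorphisms and measures with a first moment, our statements on
stationary measures overlap with \cite{EL}. We do not settle the question
of Margulis completely: Theorem \ref{main} does not cover non-trivial
abelian or compact constituents. Unlike \cite{BFLM,HLL1,HLL2,HS}, we
obtain only Ces\`aro convergence, and no rate.

The proofs use neither sum-product estimates nor exponential drift, and
do not rely on the classification theorems quoted above. We begin with an
irreducible torus and a finitely supported $\mu$. A pigeonhole argument,
close to that of Einsiedler and Fish \cite{EF}, shows that the walk
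creates entropy. This entropy is then turned into a Haar component, in
the spirit of Host's theorem \cite{Ho}, of Hochman's proof of it
\cite{Hoc}, and of local entropy averages \cite{HSh}. The cancellation
needed for this comes from Lemma \ref{perturb}.

We pass to reducible tori by induction on the dimension. Abelian pieces
are removed by the Cauchy--Schwarz inequality, as in \cite{HLL2}. For
non-abelian pieces we use additive quadruples, as in \cite{Go}; this is
what removes any comparison between growth rates. Finally, the passage to
arbitrary $\mu$ uses the coupling of Frisch and Vigdorovich \cite{FV}. We
apply it with a classification of stationary measures as input, because
pointwise equidistribution is false for endomorphisms.

The paper is organized as follows. Sect.~\ref{prelim} contains notation
and preliminary lemmas. Sect.~\ref{irred} treats the irreducible case and
Sect.~\ref{induct} the induction. In Sect.~\ref{pfmeasures} we prove
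Theorems \ref{measures} and \ref{tool} and Corollary \ref{cor}. In
Sect.~\ref{pfmain} we prove Theorem \ref{main}.

\section{Spans, growth, limit measures}\label{prelim}

\emph{In Sects.~\ref{prelim}--\ref{induct} we assume that $G$ is Zariski
connected.} We denote by $R$, $A$ and $A_\R$ the spans of $\Gamma$ over
$\Z$, $\Q$ and $\R$. They are rings. The elements of $\Gamma$ are
invertible in $A$, and also in $R$ if $\Gamma\subset GL(d,\Z)$. By
connectedness, $\Gamma$ is not contained in a finite union of proper
subspaces of $A_\R$. Logarithms are in base $2$.

A \emph{$\Gamma$-torus} is a torus $Y=V/\Lambda$ with a unital ring
homomorphism $R\to\End(Y)$. We write $p:V\to Y$ for the projection, and
$\tilde x$ for the lift of $x\in Y$ to a fixed fundamental
parallelepiped. The character group $M$ of $Y$ is a right $R$-module, and
$M_\Q=M\otimes\Q$. We put $e(t)=e^{2\pi it}$ and $\hat\nu(k)=\int e(\la
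k,x\ra)\,d\nu(x)$, so that $\widehat{\gamma\nu}(k)=\hat\nu(k\gamma)$.

We call $Y\ne0$ \emph{irreducible} if its only invariant subtori are $0$
and $Y$, and \emph{abelian} if $\Gamma$ acts on it by commuting maps. The
composition factors of $V$ are simple $A_\R$-modules, hence constituents
of $\Gamma$. If $Y$ is irreducible, $A$ acts through a simple algebra,
which acts faithfully on each of them. They are then abelian if and only
if $Y$ is.

Let $\mu$ generate $\Gamma$. \emph{We assume that $\mu(\{1\})>0$.} This
is harmless: the measure $\frac12(\mu+\delta_1)$ has the same stationary
measures, it inherits $(H_3)$, and by the law of large numbers its
average $P_{2N}$ differs from the average $P_N$ of $\mu$ by $o(1)$ in
total variation. Let $\omega=(g_1,g_2,\dots)$ be an i.i.d.\ sequence with
law $\mu$, and $w_n=g_1\cdots g_n$.

We use the following standard facts (see \cite{BQb}). The restriction of
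a stationary measure to a Borel set $B$ with $\Gamma B\subset B$ is
stationary. Hence an ergodic, that is extremal, stationary measure $\nu$
gives $B$ measure $0$ or $1$. On a compact metrizable space, $\nu$-a.e.\
$x$ is then \emph{generic}, that is $P_N*\delta_x\to\nu$. A stationary
measure on a countable set on which $\Gamma$ acts by bijections is
invariant and carried by finite orbits. We also need the limit measures
of Furstenberg, in the form due to Guivarc'h and Raugi. None of these
facts requires connectedness.

\begin{proposition}[\cite{GR}; see also \cite{BQb}]\label{limit}
Let $\nu$ be a stationary measure on a compact metrizable
$\Gamma$-space. For a.e.\ $\omega$ there is a probability measure
$\nu_\omega$ such that $w_n\gamma\nu\to\nu_\omega$ for all
$\gamma\in\Gamma$. Moreover $\E\,\nu_\omega=\nu$ and
$\nu_\omega=g_1\nu_{(g_2,g_3,\dots)}$.
\end{proposition}

In particular $\mu^{*n}*\gamma\nu\to\nu$ for every $\gamma\in\Gamma$.

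\begin{lemma}\label{fg}
$\Gamma$ contains a finitely generated sub-semigroup which is Zariski
dense in $G$.
\end{lemma}
\begin{proof}
Choose a finitely generated sub-semigroup for which the identity
component $H$ of the Zariski closure has maximal dimension. Adding
finitely many generators does not change $H$. Hence $H$ is a normal
$\Q$-subgroup of $G$, and every finite subset of $\Gamma$ generates a
finite subgroup of $(G/H)(\Q)$. The finite subgroups of $GL(n,\Q)$ have
bounded order. So the image of $\Gamma$ in $G/H$ is finite, and $H=G$.
\end{proof}

The next lemma allows us to insert any prescribed measure into the walk.

\begin{lemma}\label{insert}
\emph{(a)} For every finitely supported probability measure $\zeta$ on
$\Gamma$ there is a probability measure $\kappa$ on $\Gamma$ such that
$P_N-P_N*\zeta*\kappa\to0$ in total variation.

\emph{(b)} We have $\sup_H\mu^{*n}(H)\to0$, where $H$ runs over the
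proper linear subspaces of $A_\R$.
\end{lemma}
\begin{proof}
Since $\mu(\{1\})>0$, there are $r\ge1$ and $t\in(0,1)$ such that
$\rho=\mu^{*r}-t\zeta\ge0$. By telescoping,
\begin{equation}\label{tele}
\mu^{*rn}=\rho^{*n}+\sum_{i<n}\mu^{*r(n-1-i)}*\zeta*t\rho^{*i}.
\end{equation}
The mass of $\rho^{*n}$ is $(1-t)^n$, and $\|P_N*\mu^{*j}-P_N\|\le2j/N$.
This gives (a) with $\kappa=\sum_{i\ge0}t\rho^{*i}$.

For (b), choose inductively $J$ elements of $\Gamma$, any $\dim A$ of
which are linearly independent, and let $\zeta$ be uniform on them. Then
$\zeta(g^{-1}Hg'^{-1})\le J^{-1}\dim A$ for all $H$ and all
$g,g'\in\Gamma$. By \eqref{tele}, $\mu^{*j}(H)\le(1-t)^n+J^{-1}\dim A$
for $j\ge rn$.
\end{proof}

\begin{lemma}\label{growth}
\emph{(a)} There is $c>0$ such that the image of $\mu^{*n}$ in any
non-commutative simple quotient of $A$ has all its atoms of mass at most
$2^{-cn}$.

\emph{(b)} Let $\psi$ be a homomorphism from $\Gamma$ to a finite or
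commutative semigroup. For every $J$ there are $a_1,\dots,a_J\in\Gamma$
which have the same image under $\psi$, and pairwise distinct images in
every non-commutative simple quotient of $A$.
\end{lemma}
\begin{proof}
(a) The group generated by the image of $\Gamma$ has connected Zariski
closure and spans a non-commutative simple algebra. By the Lie--Kolchin
theorem it is not virtually solvable. By the Tits alternative \cite{T} it
contains a non-abelian free group, so its regular representation has no
almost invariant vectors. Since $\mu(\{1\})>0$, it follows that
convolution by $\mu$ has norm less than $1$ on its $\ell^2$ space. This
gives (a).

(b) By Lemma \ref{fg} we may assume that $\mu$ has finite support. Then
$\psi$ takes $n^{O(1)}$ values on $\supp\mu^{*n}$, so one of its fibers
has mass at least $n^{-O(1)}$. For large $n$, (a) allows us to choose the
$a_j$ one after another in this fiber.
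\end{proof}

\section{Finitely supported walks on an irreducible torus}\label{irred}

In this section $\mu$ has finite support and $Y$ is irreducible and
non-abelian. Replacing $\Gamma$ by its image, we take $Y=\T^d$ and
$V=\R^d$. Then $A$ is a non-commutative simple algebra.

\begin{theorem}\label{simple}
If no constituent is compact, every ergodic stationary measure on $Y$ is
either Haar measure or carried by torsion points.
\end{theorem}

Write $A_\R=\bigoplus_iA_i$ as a sum of simple algebras, and put
$V_i=A_iV$. Components are denoted by $a^{(i)}$ and $v^{(i)}$. We fix a
basis in each $V_i$, and use the sup norm on $V$ and operator norms on
the $A_i$. An element $a\in A_\R$ is \emph{full} if every $a^{(i)}$ is
non-zero. Since $A$ is simple, its non-zero elements are full. Let $\cZ$
be the group of those $z\in A_\R$ for which every $z^{(i)}$ is a positive
real scalar.

Let $\chi_i=\lim\frac1n\log\|(g_n\cdots g_1)^{(i)}\|$; this limit exists
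a.e.\ and is constant. Put $V^+=\bigoplus_{\chi_i>0}V_i$ and
$W=\bigoplus_{\chi_i\le0}V_i$, and let $v\mapsto v^+$ be the projection
onto $V^+$ along $W$. We have $V^+\ne0$. Otherwise half of the mass of
$\mu^{*n}$ would be carried by $2^{o(n)}$ integer matrices, contrary to
Lemma \ref{growth}(a). By irreducibility, $W\cap\Q^d=0$. The projection
onto $V^+$ has algebraic entries, so Liouville's inequality gives an
integer $C_1\ge1$ such that
\begin{equation}\label{liou}
\|v^+\|\ge C_1^{-1}\|v\|^{-C_1}\qquad(v\in\Z^d\setminus\{0\}).
\end{equation}

Let $C$ be a large integer, depending only on $\mu$, which will be fixed
in the proof of Lemma \ref{entropy}. We say that $n$ is \emph{resonant}
for $x\in Y$ if there are an integer $1\le q\le2^{Cn}$ and $y\in
q^{-1}\Z^d$ such that
\[
\|y\|\le2^{Cn},\qquad\|(\tilde x-y)^+\|\le2^{-10C_1Cn}.
\]
Theorem \ref{simple} will follow from the next proposition.

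\begin{proposition}\label{haarpart}
Suppose that, for infinitely many $n$, we are given $x_n\in Y$ for which
$n$ is not resonant. Then there are integers $N_n\to\infty$ such that
every limit point of $P_{N_n}*\delta_{x_n}$ dominates a positive multiple
of Haar measure.
\end{proposition}

Its proof needs three lemmas. For a probability measure $\sigma$ on $Y$,
let $H_t(\sigma)$ be the entropy of the law of $\tilde x^+$ with respect
to the partition of $V^+$ into dyadic cubes of side $2^{-t}$. It is a
concave function of $\sigma$.

\begin{lemma}\label{entropy}
Put $C_2=11C_1C$.

\emph{(a)} There are $c_0>0$ and $r\ge1$ such that
$H_{C_2n}(\mu^{*(n+r)}*\delta_x)\ge c_0n$ whenever $n\ge1$ is not
resonant for $x$.

\emph{(b)} If $x\notin p(\Q^d+W)$, infinitely many $n$ are not resonant
for $x$.
\end{lemma}
\begin{proof}
(a) Choose $r$ such that $\supp\mu^{*r}$ contains a basis $(\gamma_j)$ of
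$A$. To $b\in\supp\mu^{*n}$ we attach the list of the cubes of side
$2^{-C_2n}$ which contain the points $(\widetilde{b\gamma_jx})^+$. We
claim that this list determines $b$.

Suppose that $b\ne b'$ have the same list. Then
\[
(b-b')\gamma_j\tilde x\in\Z^d+v_j,\qquad\|v_j\|=O(1),\quad
\|v_j^+\|\le2^{-C_2n}.
\]
Since $A(b-b')A=A$, we can write $q=\sum_jr_j(b-b')\gamma_j$ with an
integer $q\ge1$ and $r_j\in R$. This is a linear system of fixed size
whose coefficients are integers of size $2^{O(n)}$. By Cramer's rule we
can take $q,\|r_j\|\le2^{O(n)}$, with constants depending only on $\mu$.
Hence $\tilde x=y+q^{-1}\sum_jr_jv_j$ with $y\in q^{-1}\Z^d$. If $C$ is
large enough, this says that $n$ is resonant. The claim follows.

When $b$ has law $\mu^{*n}$, its entropy is at least $cn$ by Lemma
\ref{growth}(a). By the claim,
$\sum_jH_{C_2n}(\mu^{*n}*\delta_{\gamma_jx})\ge cn$. Now (a) follows by
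concavity.

(b) Suppose that $n$ and $n+1$ are resonant, with data $(q,y)$ and
$(q',y')$. For large $n$, the integer vector $v=qq'(y-y')$ satisfies
$\|v\|\le2^{4Cn}$ and $\|v^+\|\le2^{1-7C_1Cn}$. By \eqref{liou}, $y=y'$.
So, if all large $n$ are resonant, $y$ is eventually constant and
$(\tilde x-y)^+=0$.
\end{proof}

The second lemma finds approximate additive cubes of arbitrary dimension
in $\Gamma$. Their edges have comparable sizes, uniformly in the
dimension.

\begin{lemma}\label{perturb}
There is a compact set $\Omega\subset A_\R$ of full elements with the
following property. For all $J\ge1$ and $\eta>0$ there are $z\in\cZ$,
$X_1,\dots,X_J\in\Omega$, and elements $a_U\in\Gamma$ indexed by the
subsets $U$ of $\{1,\dots,J\}$, such that
\[
\Big\|z(a_U-a_\emptyset)-\sum_{j\in U}X_j\Big\|\le\eta\quad
\text{for all }U.
\]
\end{lemma}
\begin{proof}
If $u,u'$ are full, the set of $c$ with $(ucu')^{(i)}=0$ is a proper
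subspace of $A_\R$. So, given finitely many such pairs $(u,u')$, there is
$c\in\Gamma$ for which all the $ucu'$ are full.

Let $\cS$ be the closure of the semigroup $\cZ\Gamma$, and let $\Pi$ be a
full element of $\cS$ of minimal rank on $V$. Replacing $\Pi$ by a
suitable $\Pi c$, we may assume that $\Pi^2$ is full. Then $V=E\oplus
\ker\Pi$, where $E=\Pi V$. Let $\cS_0$ be the closed semigroup of those
$s\in\cS$ which map $V$ into $E$ and vanish on $\ker\Pi$. By minimality,
its full elements are invertible on $E$. The set of $s\in\cS_0$ with all
$\|s^{(i)}\|=1$ is compact. Hence the full elements of $\cS_0$ have
uniformly bounded condition number on each $E_i=E\cap V_i$.

Fix $n$. For $\alpha\in\supp\mu^{*l}$ we have
$\log\|\alpha^{(i)}\|=O(l)$. So this support can be divided into
polynomially many (in $l$) classes, in each of which
\[
\|(\alpha'-\alpha)^{(i)}\|\le n^{-1}\|\alpha^{(i)}\|\quad
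\text{for all }i.
\]
By Lemma \ref{growth}(a), for large $l$ some class contains two elements
$\alpha_n\ne\alpha_n'$. Their difference is full. Passing to a
subsequence, we find $s_n,t_n\in\cZ$ with $t_n^{-1}\to0$, and full
elements $B_0,X_0$, such that
\[
s_n\alpha_n\to B_0,\qquad t_ns_n(\alpha'_n-\alpha_n)\to X_0.
\]

Choose $c,c'\in\Gamma$ such that $B=\Pi cB_0c'\Pi$ and $X=\Pi cX_0c'\Pi$
are full. Take $\pi_n\in\Gamma$ having $\cZ$-multiples which tend to
$\Pi$. Put $\beta_n=\pi_nc\alpha_nc'\pi_n$ and
$\beta'_n=\pi_nc\alpha'_nc'\pi_n$. For suitable $f_n\in\cZ$,
\[
f_n\beta_n\to B,\qquad t_nf_n(\beta_n'-\beta_n)\to X.
\]
Multiplying $f_n$, $B$ and $X$ by a fixed element of $\cZ$, we arrange
that $B$ has determinant $\pm1$ on each $E_i$. The powers $B^j$, $j\ge1$,
are full elements of $\cS_0$. Therefore the positive and negative powers
of $B|_E$ are bounded. Since $X$ maps $V$ into $E$ and vanishes on
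$\ker\Pi$, the closure $\Omega$ of $\{B^iXB^j:i,j\ge0\}$ is a compact set
of full elements.

Let $a_U$ be the product of $J$ factors, the $j$-th being $\beta_n'$ if
$j\in U$ and $\beta_n$ otherwise. We expand it in powers of
$\beta_n'-\beta_n$. Since $t_n^{-1}\to0$, only the terms of first order
survive:
\[
\lim_nt_nf_n^J(a_U-a_\emptyset)=\sum_{j\in U}B^{j-1}XB^{J-j}.
\]
It remains to take $n$ large.
\end{proof}

\begin{lemma}\label{osc}
Let $F\subset\Z^d\setminus\{0\}$ be finite and let
$\varepsilon,\theta\in(0,1)$. There are $l\ge1$, $z\in\cZ$ and a finitely
supported probability measure $\zeta$ on $\Gamma$ such that
\[
\Big|\iint e(\la k,bwav\ra)\,d\mu^{*l}(b)\,d\zeta(a)\Big|\le\varepsilon
\]
for all $k\in F$, $w\in\Gamma$ and $v\in V$ satisfying
\begin{equation}\label{window}
\theta\le\max_i\|w^{(i)}\|\,\|v^{(i)}\|/z^{(i)}\le1.
\end{equation}
\end{lemma}
\begin{proof}
Consider the trilinear forms on $A_\R$ given by
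\[
f(b,c,c')=\la k,b\bar wcXc'u\ra,
\]
where $k\in F$, $X\in\Omega$, $\theta\le\|u\|\le1$, and $\|\bar
w^{(i)}\|=1$ for all $i$. They form a compact family. None of them is
zero, because $A_\R\bar wA_\R XA_\R=A_\R$ and $kA=M_\Q$.

By Lemma \ref{insert}(b), choose $l$ such that $\mu^{*l}$ gives mass at
most $\varepsilon/12$ to every proper subspace. Let $b,c,c'$ be
independent with law $\mu^{*l}$. Each $f$ vanishes with probability at
most $\varepsilon/4$. Since the family is compact and $\mu^{*l}$ has
finite support, there is $\theta'>0$ such that, for each $f$, we have
$|f|<\theta'$ with probability at most $\varepsilon/4$. Choose $t>0$ such
that $t\theta'\le1/2$ and $t|f(b,c,c')|\le1/2$ always. Then choose $J$
with $\cos(\pi t\theta')^{J/2}\le\varepsilon/4$.

Apply Lemma \ref{perturb} with this $J$ and a small $\eta$, and multiply
the resulting $z$ by $t$. Let $\zeta$ be the law of $ca_Uc'$, where $U$
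is uniformly distributed. Given $w$ and $v$, put $\bar
w^{(i)}=w^{(i)}/\|w^{(i)}\|$ and $u^{(i)}=\|w^{(i)}\|v^{(i)}/z^{(i)}$.
Then
\[
\la k,bwca_Uc'v\ra=\la k,bwca_\emptyset c'v\ra
+t\sum_{j\in U}f_j(b,c,c')+O(\eta),
\]
where the $f_j$ belong to our family and the implied constant does not
depend on $w$, $v$ or $\eta$. For fixed $b,c,c'$, the average over $U$ of
the exponential has modulus $\prod_j|\cos(\pi tf_j)|+O(\eta)$. By
Markov's inequality, outside an event of probability at most
$\varepsilon/2$, at least half of the $|f_j|$ are at least $\theta'$. The
integral is therefore at most $3\varepsilon/4+O(\eta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{haarpart}]
Choose an integer $C_3\ge2$ with $C_3\chi_i>2C_2$ whenever $\chi_i>0$,
and an integer $C_4\ge1$ with $\|g\|\le2^{C_4}$ on $\supp\mu$. Put
\[
N=C_3n,\qquad N_n=2N,\qquad\beta=c_0/(8C_3C_4).
\]
Fix $\varepsilon\in(0,1)$ and a finite set $F\subset\Z^d\setminus\{0\}$.
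Choose an integer $m$ so large that $L=C_4m$ satisfies $\beta L\ge4$ and
$3^d2^{-\beta L}\le\varepsilon$. Let $l,z,\zeta$ be given by Lemma
\ref{osc} with $\theta=2^{-L-1}$. All these data are fixed while
$n\to\infty$.

Truncating and normalizing the measure given by Lemma \ref{insert}(a), we
get a finitely supported probability measure $\kappa$ on $\Gamma$ with
$P_N\ge\frac12P_N*\zeta*\kappa-o(1)$. Here $o(1)$ is a measure whose mass
tends to zero. Put $\sigma=\kappa*\mu^{*(n+r)}*\delta_{x_n}$. For large
$n$ we have $P_{2N}\ge\frac12\mu^{*l}*P_N*\mu^{*(n+r)}$, hence
\begin{equation}\label{dom}
P_{2N}*\delta_{x_n}\ge\tfrac14\,\mu^{*l}*P_N*\zeta*\sigma-o(1).
\end{equation}
For fixed $\gamma$, the cube containing $(\widetilde{\gamma x})^+$
determines the cube of the same size containing $\tilde x^+$ up to a
bounded number of choices. By concavity and Lemma \ref{entropy}(a), it
follows that $H_{C_2n}(\sigma)\ge c_0n/2$ for large $n$. We identify
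$\sigma$ with its lift to $V$.

\emph{Step 1: entropy increments.} For a vector $s=(s_i)$ of integers,
let $\cD_s$ be the partition of $V$ into products of dyadic cubes of side
$2^{-s_i}$ in $V_i$. Let $h(s)$ be the entropy of $\sigma$ with respect
to $\cD_s$; it is non-decreasing in each $s_i$. We write $s+L$ for
$(s_i+L)$. For $w\in\Gamma$ put
\[
s(w)_i=\big\lceil\log(\|w^{(i)}\|/z^{(i)})\big\rceil,
\]
and let $s^j=s(g_j\cdots g_1)$. Then $s^{j+m}\le s^j+L$, so
\[
\sum_{j<N}\big(h(s^j+L)-h(s^j)\big)\ge
\sum_{N\le j<N+m}h(s^j)-\sum_{j<m}h(s^j).
\]
The last sum is $O(1)$. With probability tending to $1$, we have
$s^j_i\ge C_2n$ whenever $N\le j<N+m$ and $\chi_i>0$. In that case the
right side is at least $mc_0n/2-O(1)$. The left side is always
non-negative. Thus, for large $n$,
\begin{equation}\label{incr}
\int\big(h(s(w)+L)-h(s(w))\big)\,dP_N(w)\ge\frac{mc_0}{4C_3}=2\beta L.
\end{equation}

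\emph{Step 2: the diffuse part of $\sigma$.} Put
\[
I_s(x)=\log\frac{\sigma(\cD_s(x))}{\sigma(\cD_{s+L}(x))},
\]
and let $\sigma_s$ be the restriction of $\sigma$ to $\{I_s\ge\beta L\}$.
A cell of $\cD_s$ contains $2^{dL}$ cells of $\cD_{s+L}$, so
$\sigma\{I_s>dL+t\}\le2^{-t}$. Hence
\[
h(s+L)-h(s)=\int I_s\,d\sigma\le\beta L+dL\,\sigma_s(V)+2.
\]
By \eqref{incr}, the measure
\[
\tau_n=\iiint bwa\,\sigma_{s(w)}\;d\mu^{*l}(b)\,dP_N(w)\,d\zeta(a)
\]
on $Y$ has mass at least $\beta/(2d)$. Clearly
$\tau_n\le\mu^{*l}*P_N*\zeta*\sigma$.

\emph{Step 3: Fourier coefficients.} Fix $w$, put $s=s(w)$, and let
$\sigma_D$ be the restriction of $\sigma_s$ to a cell $D$ of $\cD_s$. If
$x,y\in D$ lie in cells of $\cD_{s+L}$ with disjoint closures, then
$v=x-y$ satisfies \eqref{window}. The other pairs have
$\sigma_D\otimes\sigma_D$-measure at most $3^d2^{-\beta L}\sigma(D)^2$.
Expanding the square and using Lemma \ref{osc}, we get for $k\in F$
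\[
\iint|\hat\sigma_D(kbwa)|^2\,d\mu^{*l}(b)\,d\zeta(a)\le
2\varepsilon\,\sigma(D)^2.
\]
We apply the Cauchy--Schwarz inequality, sum over $D$ and integrate in
$w$. This gives $|\hat\tau_n(k)|\le\sqrt{2\varepsilon}$.

By \eqref{dom}, any limit point $\nu$ of $P_{2N}*\delta_{x_n}$ therefore
dominates a measure of mass at least $\beta/(8d)$ whose Fourier
coefficients on $F$ are at most $\sqrt{2\varepsilon}$ in modulus. Neither
$\beta$ nor $N_n$ depends on $\varepsilon$ or $F$. Letting
$\varepsilon\to0$ and $F$ exhaust $\Z^d\setminus\{0\}$, we see that $\nu$
dominates $\beta/(8d)$ times Haar measure.
\end{proof}

The non-expanded directions are dealt with by one more lemma.

\begin{lemma}\label{vector}
If a constituent $E$ carries a stationary measure $\eta\ne\delta_0$, then
$E$ is compact.
\end{lemma}
\begin{proof}
The support of $\eta$ spans $E$, by irreducibility. Apply Proposition
\ref{limit} to the one-point compactification of $E$. Since
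$\E\,\eta_\omega=\eta$, we can choose $\omega$ with $\eta_\omega(E)=1$
and $\eta_\omega\ne\delta_0$. The sequence $w_n$ is bounded in $\End(E)$.
Otherwise some limit $u\ne0$ of $w_n/\|w_n\|$ would satisfy $\eta(\ker
u)=1$.

Let $u$ be a limit point of $w_n$. Then $u\gamma\eta=\eta_\omega$ for all
$\gamma\in\Gamma$, and $u\ne0$. Let $\xi\ne0$ be a linear form which
factors through $u$. The law of $\xi\gamma v$ under $\eta$ does not
depend on $\gamma$. As before, this implies that $\xi\Gamma$ is bounded.
This set spans $E^*$, so $\Gamma$ is bounded in $\End(E)$.

The sets $\{v:\sup_\gamma\|\gamma v\|\le t\}$ are bounded and invariant,
and they now exhaust $E$. Restricting $\eta$ to one of them, we may
assume from the start that $\eta$ has bounded support. Then the positive
definite quadratic form $\xi'\mapsto\int(\xi'v)^2d\eta(v)$ is constant on
$\xi\Gamma$, hence on $\xi G$. So the group $G$ is bounded in $\End(E)$,
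and it preserves a Euclidean norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
Let $\nu$ be ergodic. Suppose that it has a generic point outside
$p(\Q^d+W)$. By Lemma \ref{entropy}(b) and Proposition \ref{haarpart},
$\nu$ dominates a positive multiple of Haar measure. Haar measure is
stationary, so it equals $\nu$.

Otherwise there is $q\ge1$ such that $qx\in p(W)$ for $\nu$-a.e.\ $x$.
Since $p$ is injective on $W$, the law of $qx$ lifts to a stationary
measure on $W$. The space $W$ is a direct sum of constituents, so this
measure is $\delta_0$ by Lemma \ref{vector}.
\end{proof}

\section{Random walks on a torus and its factor tori}\label{induct}

We return to a general $\Gamma$ with connected Zariski closure and a
general $\mu$. The powers of the ideal of $A$ generated by the
commutators $ab-ba$ decrease to an ideal $\fa$, and $\fa^2=\fa$. An ideal
$\mathfrak b$ contains $\fa$ if and only if all simple quotients of
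$A/\mathfrak b$ are commutative. In particular, the elements given by
Lemma \ref{growth}(b) satisfy
\begin{equation}\label{gen}
A(a_i-a_j)A\supset\fa\qquad(i\ne j).
\end{equation}

For a point $x$ of a $\Gamma$-torus $Y$, put
\[
\cN(x)=\{k\in M_\Q:\la k\fa,\tilde x\ra\subset\Q\}.
\]
This is a submodule of $M_\Q$, and $k\in\cN(x)$ if and only if
$k\fa\subset\cN(x)$. Let $T(x)$ be the invariant subtorus annihilated by
$\cN(x)\cap M$. A linear system with rational coefficients which has a
real solution has a rational one. Therefore
\begin{equation}\label{small}
\tilde x\in\Q\Lambda+\{v\in V:\fa v\subset\operatorname{Lie}T(x)\}.
\end{equation}
Since $\fa\gamma=\fa$, we have $\cN(\gamma x)=\cN(x)$ for
$\gamma\in\Gamma$. So, for an ergodic stationary measure $\nu$, the
module $\cN(x)$ is $\nu$-a.e.\ equal to a constant $\cN_\nu$. The aim of
this section is the following theorem.

\begin{theorem}\label{induction}
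Assume that
\begin{itemize}
\item[(i)] on every irreducible non-abelian $\Gamma$-torus, each ergodic
stationary measure is Haar measure or is carried by torsion points;
\item[(ii)] either no constituent is abelian, or $(H_3)$ holds.
\end{itemize}
Then, for every ergodic stationary measure $\nu$ on a $\Gamma$-torus $Y$,
we have $\hat\nu(k)=0$ for all $k\in M\setminus\cN_\nu$.
\end{theorem}

We need some preparation, beginning with finite and abelian extensions.

\begin{lemma}\label{peel}
Let $\nu$ be a stationary measure on $Y$. Let $\cN\subset M_\Q$ and
$M'\subset M$ be submodules, and suppose that $\Gamma$ acts on $M/M'$
through a finite or commutative semigroup. If $\hat\nu=0$ on
$M'\setminus\cN$, then $\hat\nu(k)=0$ for every $k\in M$ with
$k\fa\not\subset\cN$.
\end{lemma}
\begin{proof}
Take $a_1,\dots,a_J$ as in Lemma \ref{growth}(b), with the same action on
$M/M'$. By Proposition \ref{limit} and the Cauchy--Schwarz inequality,
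\[
|\hat\nu(k)|^2=\lim_n\Big|\E\,\frac1J\sum_j\hat\nu(kw_na_j)\Big|^2
\le\limsup_n\E\,\frac1{J^2}\sum_{i,j}\hat\nu\big(kw_n(a_i-a_j)\big).
\]
Let $i\ne j$. The character $kw_n(a_i-a_j)$ lies in $M'$. By \eqref{gen},
it lies in $\cN$ only when $w_n$ belongs to a certain proper subspace of
$A$. By Lemma \ref{insert}(b), the right side is at most $1/J$.
\end{proof}

For non-abelian extensions we use additive quadruples. Let $\pi:X\to B$
be a continuous surjective homomorphism of compact metrizable abelian
groups, with kernel $Y_1$. Let $\rho$ be a probability measure on $X$
whose image is the Haar measure $m_B$, and let $\rho=\int\rho^s\,dm_B(s)$
be its disintegration. Choose $(s_1,\dots,s_4)$ according to Haar measure
on the group $\{s_1-s_2-s_3+s_4=0\}$, and then independent points $x_i$
with laws $\rho^{s_i}$. We denote by $Q(\rho)$ the law of
$x_1-x_2-x_3+x_4\in Y_1$. For a character $\chi$ of $Y_1$,
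\begin{equation}\label{U2}
\widehat{Q(\rho)}(\chi)=\sum_{k|_{Y_1}=\chi}|\hat\rho(k)|^4.
\end{equation}
Indeed, let $k_0$ extend $\chi$, and put $\phi(s)=\widehat{\rho^s}(k_0)$.
The left side is $\|\phi*\phi\|_2^2$, and \eqref{U2} is Parseval's
identity.

\begin{lemma}\label{inverse}
If $Q(\rho)$ has an atom, there is a non-zero measure $\rho'\le\rho$ with
the following property. For all $\varepsilon>0$ and $n\ge1$, only
finitely many characters of $B$ are sums of at most $n$ elements of the
set $\{k\in\hat X:|\hat\rho'(k)|\ge\varepsilon\}$.
\end{lemma}
\begin{proof}
Only the atomic parts of the $\rho^s$ contribute to an atom of $Q(\rho)$.
By the Lusin--Novikov theorem, the atoms of the $\rho^s$ are covered by
countably many Borel sections of $\pi$. We select four sections which
contribute to the atom, and fix a suitable value of $s_3$. Since
$s_2=s_1+s_4-s_3$, we obtain Borel maps $f,f',f'':B\to X$ and a set
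$E\subset B^2$ of positive measure such that $f$ is a section and
\[
f(s)+f'(t)=f''(s+t),\qquad\rho^s(\{f(s)\})>0\qquad\text{for }(s,t)\in E.
\]
Approximating $E$ by finite unions of rectangles, we find sets
$S,S'\subset B$ of positive measure such that, for each $s\in S$, we have
$(s,t)\in E$ for at least three quarters of the $t\in S'$.

For $h\in B$, let $S_h$ be the set of $s\in S$ such that both $(s+h,t)$
and $(s,t+h)$ lie in $E$ for more than half of the $t\in S'$.
Translations are continuous in $L^1$, so $m_B(S\setminus S_h)\to0$ as
$h\to0$. For such $s$ and $t$,
\[
f(s+h)-f(s)=f'(t+h)-f'(t).
\]
Any two points of $S_h$ have an admissible $t$ in common. Hence
$f(s+h)-f(s)$ is equal on $S_h$ to a constant $y(h)$, and $\pi(y(h))=h$.

Put $\phi(s)=1_S(s)\rho^s(\{f(s)\})$ and $\rho'=f_*(\phi\,m_B)\le\rho$.
Then
\[
\|\delta_{y(h)}*\rho'-\rho'\|\le2m_B(S\setminus S_h)+
\|\phi(\cdot-h)-\phi\|_1\longrightarrow0\quad(h\to0).
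\]
So $e(\la k,y(h)\ra)\to1$ uniformly over the $k$ with
$|\hat\rho'(k)|\ge\varepsilon$. The same holds for sums of at most $n$
such $k$. Those sums which are characters of $B$ thus form an
equicontinuous orthonormal family on $B$, and such a family is finite.
\end{proof}

If $Y$ has no abelian quotient torus, then $M_\Q$ has no simple submodule
on which $A$ acts commutatively. In that case
\begin{equation}\label{noab}
\xi\fa\ne0\quad\text{and}\quad\dim\xi A\ge2\qquad
\text{for all }\xi\in M_\Q\setminus\{0\}.
\end{equation}

\begin{proposition}\label{extension}
Suppose that $Y$ has no abelian quotient torus. Let $Y_1\ne0,Y$ be an
invariant subtorus on which Haar measure is the only non-atomic
stationary measure. Let $\nu$ be an ergodic stationary measure on $Y$
whose image in $Y/Y_1$ is Haar measure. Then $\hat\nu(k)=0$ for every
$k\in M$ with $kA=M_\Q$.
\end{proposition}
\begin{proof}
Let $M_2\subset M$ be the annihilator of $Y_1$; note that $k\notin M_2$.
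We first make the action on the base invertible. Let $X$ and $B$ be the
compact groups dual to $M+\Q M_2$ and $\Q M_2$. The kernel of $X\to B$ is
$Y_1$. By the Markov--Kakutani theorem and ergodic decomposition, $\nu$
lifts to an ergodic stationary measure on $X$, which we still call $\nu$.
We apply Lemma \ref{peel} to $M_2\subset q^{-1}M_2$ with $\cN=0$, for all
$q\ge1$. In view of \eqref{noab}, it shows that the image of $\nu$ in $B$
is $m_B$. The same then holds for a.e.\ $\nu_\omega$.

Each $g\in\Gamma$ acts bijectively on $\Q M_2$, so \eqref{U2} gives
$Q(g\rho)=gQ(\rho)$. Hence $\E\,Q(\nu_\omega)$ is a stationary measure on
$Y_1$. If it is Haar measure, \eqref{U2} gives $\hat\nu_\omega(k)=0$
a.e., and we are done.

Otherwise it has an atom. We can then choose $\omega$ such that
$Q(\nu_\omega)$ has an atom and $\nu_\omega$-a.e.\ point is generic for
$\nu$. Let $\rho'\le\nu_\omega$ be given by Lemma \ref{inverse}. Then
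$P_N*\rho'\to\rho'(X)\nu$. It thus suffices to prove, for each
$\varepsilon>0$, that the probability that $kw_n$ lies in the symmetric
set $S=\{|\hat\rho'|\ge\varepsilon\}$ tends to zero.

Fix $\xi\in M_2\setminus\{0\}$ and write $\xi=ka$ with $a\in A$. Given
$\eta>0$, choose $l$ such that $\mu^{*l}$ gives mass at most $\eta$ to
every proper subspace. Choose a finite set $\Phi\subset\Gamma$ with
$\mu^{*l}(\Phi)\ge1-\eta$. Call $w\in\Gamma$ bad if
$\mu^{*l}\{b:kbw\in S\}>2\eta$. For a bad $w$, the $b\in\Phi$ with
$kbw\in S$ span $A$. So $qa$ is an integer combination of them with
bounded coefficients, where $q\ge1$ and the bound depend only on $\Phi$
and $a$. Then $q\xi w\in M_2$ is a sum of a bounded number of elements of
$S$. By Lemma \ref{inverse}, $\xi w$ lies in a fixed finite set.

Since $\dim\xi A\ge2$, the bad $w$ lie in finitely many proper subspaces
of $A$. Their $\mu^{*n}$-measure tends to zero. Hence
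$\limsup_n\mu^{*(l+n)}\{w:kw\in S\}\le2\eta$, as required.
\end{proof}

Abelian quotients require a pointwise statement. It rests on a drift
function of the kind introduced by Eskin and Margulis \cite{EM}; compare
\cite{BS} for the use of a first moment.

\begin{lemma}\label{drift}
Assume $(H_3)$, and let $Y$ be a $\Gamma$-torus such that no simple
submodule of $V$ is abelian. Let $q\ge1$, $F=\{y\in Y:qy=0\}$ and
$\eta>0$. There is an open set $U\supset F$ such that
$\limsup_N(P_N*\delta_y)(U)\le\eta$ for every $y\notin F$.
\end{lemma}
\begin{proof}
We first recall why there are $n$ and $c>0$ such that
$\E\log\|w_nv\|\ge2c$ for all unit vectors $v\in V$. Otherwise we would
have unit vectors $v_n$ with $\E\log\|w_nv_n\|\le0$. A limit point of
$P_n*\delta_{\R v_n}$ would be a stationary measure on the projective
space of $V$ for which the mean of $\log(\|gv\|/\|v\|)$ is non-positive.
By Birkhoff's theorem, some $v\ne0$ would satisfy
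$\limsup\frac1n\log\|g_n\cdots g_1v\|\le0$ a.e. Such vectors form an
invariant subspace with non-positive top exponent, contrary to our
assumptions.

Let $P$ be the Markov operator of $\mu^{*n}$, and put
$u(y)=-\log\operatorname{dist}(y,F)$. The elements of $\Gamma$ are
automorphisms of $Y$ preserving $F$. So $|u(w_ny)-u(y)|\le L$, where
$L=\log\max(\|w_n\|,\|w_n^{-1}\|)$ is integrable. By dominated
convergence, $Pu-u\le-c$ wherever $u$ is larger than some $t_0>0$.

Let $\varepsilon>0$, and choose $t>t_0$ with $\E(L-t)_+\le\varepsilon$.
For $j\ge1$ put $u_j=\max(u,j)$. The function $Pu_j-u_j$ is at most
$\varepsilon$ where $u\le j-t$, at most $\varepsilon-c$ where $u\ge j+t$,
and at most $\E L$ everywhere. For large $K$, the positive function
$f=K^{-1}\sum_{j=1}^Ku_j$ therefore satisfies
\[
Pf-f\le2\varepsilon-c\,1_U\quad\text{on }Y\setminus F,\qquad
U=\{u>K+t\}.
\]
The integral of $Pf-f$ against $P_N*\delta_y$ telescopes, and it is at
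least $-O(1/N)$. Hence $\limsup_N(P_N*\delta_y)(U)\le2\varepsilon/c$.
\end{proof}

\begin{corollary}\label{pointwise}
Assume $(H_3)$, and let $Y$ be a $\Gamma$-torus for which the conclusion
of Theorem \ref{induction} holds. If $y\in Y$ and $k\in
M\setminus\cN(y)$, then $\int e(\la k,wy\ra)\,dP_N(w)\to0$.
\end{corollary}
\begin{proof}
Let $Y_k$ be the quotient of $Y$ with character group $k\fa\cap M$. Then
$k\in\cN(x)$ if and only if the image of $x$ in $Y_k$ is a torsion point.
Since $\fa^2=\fa$, no non-zero vector in the Lie algebra of $Y_k$ is
killed by $\fa$. So Lemma \ref{drift} applies to $Y_k$. Any limit point
$\nu$ of $P_N*\delta_y$ is therefore a stationary measure with
$\nu\{x:k\in\cN(x)\}=0$. By ergodic decomposition, $\hat\nu(k)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{induction}]
We use induction on $\dim Y$. Let $k\in M\setminus\cN_\nu$, so that
$k\fa\not\subset\cN_\nu$. Passing to the quotient with character group
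$kA\cap M$, we may assume that $kA=M_\Q$. There are four cases.

\textsf{Case 1.} For some $q\ge1$ and some proper invariant subtorus
$Y'$, we have $qx\in Y'$ for $\nu$-a.e.\ $x$. The induction hypothesis,
applied to the law of $qx$, gives $\hat\nu=0$ on $qM\setminus\cN_\nu$.
Lemma \ref{peel} with $M'=qM$ gives $\hat\nu(k)=0$.

\textsf{Case 2.} $Y$ has an abelian invariant subtorus $Y_1\ne0$. We
apply the induction hypothesis to $Y/Y_1$, and then Lemma \ref{peel} with
$M'$ the annihilator of $Y_1$.

\textsf{Case 3.} $Y$ has an abelian quotient $Y/Y'\ne0$, where $Y'$ is an
invariant subtorus. Then $(H_3)$ holds, by (ii). Take $a_1,\dots,a_J$ as
in Lemma \ref{growth}(b), with the same action on $Y/Y'$. By Proposition
\ref{limit} and the Cauchy--Schwarz inequality,
\begin{equation}\label{vdc}
|\hat\nu(k)|^2\le\limsup_N\frac1{J^2}\sum_{i,j}
\iint e\big(\la k,w(a_i-a_j)x\ra\big)\,dP_N(w)\,d\nu(x).
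\end{equation}
Fix $i\ne j$, and let $D$ be the set of $x$ with $k\in\cN((a_i-a_j)x)$.
By \eqref{gen}, $\fa(a_i-a_j)A=\fa$. So, if $k\notin\cN(x)$, the
$\gamma\in\Gamma$ with $\gamma x\in D$ lie in a proper subspace of $A$.
Since $\nu=\mu^{*n}*\nu$, Lemma \ref{insert}(b) gives $\nu(D)=0$.

The point $(a_i-a_j)x$ lies in $Y'$, to which Corollary \ref{pointwise}
applies by induction. Hence the terms with $i\ne j$ in \eqref{vdc} tend
to zero. We get $|\hat\nu(k)|^2\le1/J$ for every $J$.

\textsf{Case 4.} None of the above holds. If $\cN_\nu\ne0$, then
$\cN_\nu\fa\ne0$ by \eqref{noab}. The subspace in \eqref{small} is then a
proper invariant rational subspace, and by ergodicity we are in Case 1.
Hence $\cN_\nu=0$.

Let $Y_1$ be an irreducible invariant subtorus; it is non-abelian. If
$Y_1=Y$, then $\nu$ is Haar measure by (i). Otherwise the image of $\nu$
in $Y/Y_1$ is Haar measure by induction. In view of (i), Proposition
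\ref{extension} gives $\hat\nu(k)=0$.
\end{proof}

\section{Proofs of Theorems \ref{measures} and \ref{tool}}
\label{pfmeasures}

We no longer assume that $G$ is connected. Call a measure on a torus
\emph{algebraic} if it is a countable convex combination of Haar measures
$m_C$ of rational cosets $C$. The coefficient of $m_C$ is the mass of the
set of points of $C$ which lie in no smaller rational coset. There are
countably many rational cosets, so an integral of algebraic measures is
algebraic. So is the image of an algebraic measure under a homomorphism
of tori.

\begin{proof}[Proof of Theorem \ref{measures}]
The semigroup $\Gamma_0$ is Zariski dense in $G_0$. By Lemma \ref{fg}
there is a finitely supported probability measure $\mu'$, with
$\mu'(\{1\})>0$, which generates a Zariski dense sub-semigroup $\Gamma'$
of $\Gamma_0$. Let $R$, $A$ and $\fa$ refer to $\Gamma'$. By $(H_2)$ and
Theorem \ref{simple}, Theorem \ref{induction} applies to $\mu'$. Moreover
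$\fa=A$, so \eqref{small} says that $x+T(x)$ is a rational coset. Hence
every $\mu'$-stationary measure on every $\Gamma'$-torus is algebraic.

We now use the coupling of \cite{FV}. Consider the $\Gamma'$-torus
$Y=\operatorname{Hom}(R,\T^d)$, where $(a\phi)(r)=\phi(ra)$. Let $\nu$ be
an ergodic $\mu$-stationary measure on $\T^d$, and let $\omega$ be as in
Proposition \ref{limit}. Let $\mathcal K$ be the set of probability
measures on $Y$ under which $\phi(\gamma)$ has law $\nu_\omega$ for every
$\gamma\in\Gamma'$. This set is compact, convex and $\Gamma'$-invariant.
It is non-empty: by Proposition \ref{limit}, it contains every limit
point of the images of $\nu$ under the maps
\[
\T^d\to Y,\qquad x\mapsto(r\mapsto w_nrx).
\]
Hence $\mathcal K$ contains a $\mu'$-stationary measure, which is
algebraic. Its image $\nu_\omega$ under $\phi\mapsto\phi(1)$ is
algebraic, and so is $\nu=\E\,\nu_\omega$.

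Write $\nu=\sum_C\alpha(C)m_C$. Since $\gamma m_C=m_{\gamma C}$, the
weights $\alpha$ form an ergodic stationary measure on the set of
rational cosets. The semigroup $\Gamma$ acts by bijections on the set of
subtori. So the direction of any $C$ with $\alpha(C)>0$ has a finite
orbit, and it is therefore $\Gamma_0$-invariant. If $C$ contains a point
killed by $q$, so does $\gamma C$. Hence the orbit of $C$ is finite, and
by ergodicity it carries $\alpha$. If $\Gamma\subset GL(d,\Z)$, then
$\Gamma$ acts on cosets by bijections, and $\alpha$ is invariant.
\end{proof}

\begin{remark}
The last assertion of Theorem \ref{measures} needs invertibility. The
matrices $\bigl(\begin{smallmatrix}1&1\\0&2\end{smallmatrix}\bigr)$ and
$\bigl(\begin{smallmatrix}2&0\\1&3\end{smallmatrix}\bigr)$ generate a
semigroup as in Corollary \ref{cor}. The first maps both $(\frac12,0)$
and $(0,\frac12)$ to $(\frac12,0)$, and the second maps both to
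$(0,\frac12)$. So these two points carry a stationary measure which is
not invariant.
\end{remark}

\begin{proof}[Proof of Theorem \ref{tool}]
By $(H_3)$, the non-abelian constituents are not compact. So Theorem
\ref{measures} applies to the action on each irreducible non-abelian
$\Gamma$-torus, and it gives assumption (i) of Theorem \ref{induction}.
Thus \emph{the conclusion of Theorem \ref{induction} holds under
$(H_3)$}. It says that $\nu$ is invariant under the a.e.\ value $T$ of
$T(x)$. By \eqref{small} and ergodicity, the image of $\nu$ in $\T^d/T$
is carried by finitely many rational cosets of an invariant subtorus
whose Lie algebra is killed by $\fa$. On it the commutator ideal of $A$
acts nilpotently, so $\Gamma$ acts through a solvable group.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Strong irreducibility means that the only constituent is $\R^d$. It is
not abelian. It is not compact, since $\Gamma_0$ is an infinite set of
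integer matrices. Theorem \ref{measures} gives the assertion on measures.

For the ID-property, we may assume by Lemma \ref{fg} that $\Gamma$ is as
in Sect.~\ref{irred}. Here $W=0$. Let $\Sigma$ be an infinite closed
invariant set. By Proposition \ref{haarpart} it suffices to find, for
infinitely many $n$, a point of $\Sigma$ for which $n$ is not resonant.
If $\Sigma$ contains a non-torsion point, Lemma \ref{entropy}(b) applies.

Otherwise $\Sigma$ accumulates at a point $t$ of finite order $q_0$.
Given $n$, choose $v\ne0$ with $t+p(v)\in\Sigma$ and $\|v\|\le2^{-2Cn}$.
The orbit $\Gamma v$ is unbounded, by irreducibility. Applying generators
one at a time, we reach $\gamma$ with $2^{-2Cn}<\|\gamma
v\|\le2^{C_4-2Cn}$. Put $x_n=\gamma t+p(\gamma v)$. Then $\tilde
x_n=y'+\gamma v$ with $y'\in q_0^{-1}\Z^d$. If $n$ were resonant for
$x_n$, with data $(q,y)$, then $qq_0(y-y')$ would be a non-zero integer
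vector of norm $O(2^{-Cn})$. This is impossible for large $n$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pfmain}

Since $\Gamma$ is countable, it is generated by some $\mu$ with a first
moment. So (a) follows from (b). We fix any such $\mu$.

\subsection{The case when $G$ is connected}\label{conn}
As in Sect.~\ref{prelim}, we may assume that $\mu(\{1\})>0$. By a theorem
of Furstenberg \cite{F63}, a measure with a first moment on $SL(n,\R)$
has positive top exponent if its support generates an unbounded strongly
irreducible group. Hence $(H_1)$ implies $(H_3)$. As we saw in the proof
of Theorem \ref{tool}, Theorem \ref{induction} and Corollary
\ref{pointwise} then apply to every $\Gamma$-torus.

Let $I$ be the additive group generated by the elements $\gamma-1$,
$\gamma\in\Gamma$. It is an ideal of $R$, and $R=\Z+I$. By $(H_1)$ the
abelian constituents are trivial. So $I$ maps into the radical of
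$A/\fa$, and $I^s\subset\fa$ for large $s$. The trivial constituents are
handled by Weyl's differencing method.

\begin{lemma}\label{weyl}
Let $\phi:R\to\R$ be additive, and suppose that $\phi(I^s)\not\subset\Q$
and $\phi(I^{s+1})\subset\Q$ for some $s\ge1$. Then $\int
e(\phi(w))\,dP_N(w)\to0$.
\end{lemma}
\begin{proof}
By Lemma \ref{insert}(a) it suffices to find, for each $\varepsilon>0$, a
finitely supported $\zeta$ such that, for every $\gamma\in\Gamma$,
\[
\limsup_N\Big|\iint e(\phi(wa\gamma))\,dP_N(w)\,d\zeta(a)\Big|
\le\varepsilon.
\]

Let $s=1$. Choose $g\in\Gamma$ with $\phi(g-1)\notin\Q$, and $q\ge1$ with
$\phi(qI^2)\subset\Z$. Since $g$ is a unit of $R$, it permutes the finite
set $(1+I)/qI$. Hence $g^n\in1+qI$ for some $n\ge1$. The number
$\alpha=\phi(g^n-1)$ is irrational, because $g^n-1\equiv n(g-1)$ modulo
$I^2$. For $w,\gamma\in\Gamma$ we have $wg^{nj}\gamma\equiv
w\gamma+j(g^n-1)$ modulo $qI^2$. Take $\zeta$ uniform on the $g^{nj}$,
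$1\le j\le J$. The integral is then at most $|J^{-1}\sum_je(j\alpha)|$,
which is small for large $J$.

Let $s\ge2$. Choose $g\in\Gamma$ with $\phi(I^{s-1}(g-1))\not\subset\Q$,
and take $\zeta$ uniform on the $g^j$, $1\le j\le J$. We have
$(g^i-g^j)\gamma\equiv(i-j)(g-1)$ modulo $I^2$. So, for $i\ne j$, the map
$w\mapsto\phi(w(g^i-g^j)\gamma)$ satisfies the hypothesis with $s-1$. By
induction and the Cauchy--Schwarz inequality, the upper limit is at most
$J^{-1/2}$.
\end{proof}

Let $x\in\T^d$. Let $T$ be the invariant subtorus annihilated by the
saturated submodule $\{k\in\Z^d:\la kI,\tilde x\ra\subset\Q\}$. Let $k$
be non-trivial on $T$, and put $\phi(w)=\la k,w\tilde x\ra$. Then $\int
e(\phi)\,dP_N\to0$. This follows from Corollary \ref{pointwise} if
$\phi(\fa)\not\subset\Q$, and from Lemma \ref{weyl} otherwise. So every
limit point of $P_N*\delta_x$ is $T$-invariant.

The image of $Ix$ in $\T^d/T$ is a finitely generated torsion group, and
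$\Gamma x\subset x+Ix$. Hence the image of $\Gamma x$ is a finite set
$O$, which $\Gamma$ permutes transitively. The only stationary measure on
$O$ is the uniform one. Therefore $P_N*\delta_x$ converges to its
$T$-invariant lift $m_x$, which does not depend on $\mu$. The support of
$m_x$ is the preimage of $O$, so it contains $\Gamma x$. It is contained
in $\overline{\Gamma x}$, by the convergence. This proves (b).

\subsection{The general case}
Let $f=|G/G_0|$. Let $\tau_1<\tau_2<\cdots$ be the times $n\ge1$ at which
$g_n\cdots g_1\in G_0$, and let $\mu_0$ be the law of $g_{\tau_1}\cdots
g_1$. It generates $\Gamma_0$, and it has a first moment by Wald's
identity. By Sect.~\ref{conn}, the Ces\`aro averages of
$\mu_0^{*j}*\delta_x$ converge to a $\Gamma_0$-invariant measure $m^0$ of
the required form, with support $\overline{\Gamma_0x}$.

If $\gamma,\gamma'\in\Gamma$ have the same class in $G/G_0$, choose
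$a\in\Gamma$ with $a\gamma,a\gamma'\in\Gamma_0$. Then $a\gamma
m^0=a\gamma'm^0$, so $\gamma m^0=\gamma'm^0$. Let $m_x$ be the average of
the measures $\gamma m^0$ over the $f$ classes. It is $\Gamma$-invariant,
and its support is $\overline{\Gamma x}$.

Put $\kappa=\E\sum_{0\le n<\tau_1}\delta_{g_n\cdots g_1}$. The image of
$\kappa$ in $G/G_0$ is the invariant measure of the walk on this finite
group which has mass $1$ at the identity, that is, counting measure. By
the strong Markov property,
\[
\E\sum_{0\le n<\tau_J}\delta_{g_n\cdots g_1}
=\kappa*\sum_{0\le j<J}\mu_0^{*j}.
\]
Also $\E|\tau_J-fJ|=o(J)$, by the law of large numbers. Hence
$P_N*\delta_x\to f^{-1}\kappa*m^0=m_x$. This proves (b) in general.

\subsection{Closed invariant sets}
To prove (c) we may replace $\Gamma$ by $\Gamma_0$. Now $\fa=\Q I=A$. By
Sect.~\ref{conn} and \eqref{small}, $\overline{\Gamma x}$ is a finite
union of rational cosets of $T(x)$, permuted transitively by $\Gamma$. In
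particular, a strict inclusion between orbit closures raises the
dimension. So a closed invariant set $\Sigma$ is the union of the maximal
orbit closures which it contains. Suppose that there is an infinite
sequence of distinct ones, $\overline{\Gamma x_j}$.

Passing to a subsequence, we may assume that $m_{x_j}$ converges to an
invariant measure $\nu$. We may also assume that, for each $k\in\Z^d$ and
$q\ge1$, the condition $\la qkR,x_j\ra=0$ either holds for all large $j$
or fails for all large $j$. Let $L$ be the set of $k$ for which the first
alternative occurs for some $q$. It is a saturated submodule; let $T$ be
the subtorus which it annihilates. Since $L$ is finitely generated, the
images of the $x_j$ in $\T^d/T$ have bounded order for large $j$. So we
may assume that they all have the same finite orbit $O$.

Let $k\notin L$. We apply Lemma \ref{drift} to the quotient torus with
character group $kR$. For each $q$ and all large $j$, the image of $x_j$
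lies outside $F$, so the image of $m_{x_j}$ gives $U$ mass at most
$\eta$. The same then holds for $\nu$. Hence $k\notin\cN(x)$ for
$\nu$-a.e.\ $x$. On the other hand, $\nu$ is carried by $\Sigma$ and by
the preimage of $O$. So there is a point $x\in\Sigma$ above $O$ with
$T(x)=T$. Its orbit closure is the whole preimage of $O$, and it contains
all the $\overline{\Gamma x_j}$. This contradicts their maximality, and
completes the proof of Theorem \ref{main}. \hfill$\Box$

\begin{remark}\label{rcompact}
Suppose that $G$ is connected and has a non-trivial compact constituent
$E$. Then $E$ embeds in the Lie algebra of an irreducible subquotient
$Y''/Y'$ of $\T^d$. A small non-zero vector of $E$ has an infinite orbit,
contained in a small sphere. Its closure in $Y''/Y'$ is not a finite
union of cosets. The same is then true of the orbit closure of any lift
to $Y''$. If the solvable radical of $G$ is unipotent, $G$ acts on each
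non-trivial constituent through a semisimple group. In that case $(H_1)$
is thus equivalent to assertion (a) of Theorem \ref{main}.
\end{remark}

\begin{remark}\label{rliouville}
The following example, in the spirit of \cite{MP}, shows that Theorem
\ref{measures} has no counterpart for orbit closures. Let $\Gamma$ be
generated by the endomorphisms $(2h,2h)$ of $\T^2\times\T^2$, where $h$
runs over a finite symmetric generating set of $SL(2,\Z)$. It satisfies
$(H_2)$. Let $x=((\alpha,0),(\beta,0))$, where
\[
\alpha=\sum_{j\ge1}2^{-(2j)!},\qquad\beta=\sum_{j\ge1}2^{-(2j+1)!}.
\]
If $j!\le n<(j+1)!$, one of $2^n\alpha$ and $2^n\beta$ is within
$2^{n+1-(j+2)!}$ of an integer. A product of $n$ generators has the form
$(2^nh,2^nh)$ with $\|h\|\le2^{O(n)}$. So all accumulation points of
$\Gamma x$ lie in $(\T^2\times0)\cup(0\times\T^2)$, which $\Gamma x$ does
not meet. Thus $\overline{\Gamma x}$ has infinitely many isolated points,
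and it is not a finite union of cosets. It also follows that the walks on
$\T^2$ started at the irrational points $(\alpha,0)$ and $(\beta,0)$
cannot both equidistribute.
\end{remark}

\end{document}
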